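\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1~}}

\title{Fault-Tolerance at an Additive Cost:\\ Optimal Degree, Diameter and Lightness in Doubling Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1+\eps)$-spanner is \emph{$k$-fault-tolerant} if the failure of any $k$ points leaves a $(1+\eps)$-spanner for the other points. For doubling metrics, Solomon (STOC'14) built such spanners with degree $O(k)$, hop-diameter $O(\log n)$ and lightness $O(k^2+k\log n)$. Le, Solomon and Than (FOCS'23) reduced the lightness to $O(k^2)$, with no bound on the diameter.

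We show that the costs of fault-tolerance and of a small diameter add up rather than multiply. In particular, degree $O(k)$ and diameter $O(\log n)$ can be combined with the optimal lightness $O(k^2+\log n)$. More generally, for every $2\le\rho\le n$ we obtain diameter $O(\log_\rho n)$ with degree $O(k+\rho)$ and lightness $O(k^2+\rho\log_\rho n)$, as well as diameter $O(\rho\log_\rho n)$ with degree $O(k)$ and lightness $O(k^2+\log_\rho n)$. The running time is $O(n\log n+kn)$. These bounds match the known lower bounds, up to a constant factor in each parameter, for every number of faults and every diameter.

The main idea is to keep fewer than $k+1$ copies of the edges that serve only to reduce the diameter. Such edges can be destroyed, but we show that each loss costs only a few hops.
\end{abstract}

\section{Introduction}

\head{1.1 ~Euclidean Spanners.}
Let $X$ be a set of $n$ points with a metric $\delta$, for example a subset of $\mathbb R^d$. In a graph $H$ on $X$, the edge $(x,y)$ has weight $\delta(x,y)$. A \emph{$(1+\eps)$-spanner path} between $p$ and $q$ is a path of weight at most $(1+\eps)\delta(p,q)$. The graph $H$ is a \emph{$k$-fault-tolerant} ($k$-FT) \emph{$(1+\eps)$-spanner} if, for every $F\subseteq X$ with $|F|\le k$, any two points of $X\setminus F$ are joined by such a path in $H\setminus F$. It has \emph{diameter} at most $h$ if these paths can always be chosen with at most $h$ edges. Its \emph{degree} is its maximum vertex degree, and its \emph{lightness} is its weight $\omega(H)$ divided by $\omega(MST(X))$.

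FT spanners go back to Levcopoulos et al.\ \cite{LNS98}. In Euclidean spaces of constant dimension, Czumaj and Zhao \cite{CZ03} attained the optimal degree $O(k)$ and lightness $O(k^2)$; see Kapoor and Li \cite{KL13} for a fast algorithm. Neither work bounds the diameter.

Without faults, the price of a small diameter is well understood. Elkin and Solomon \cite{ES13} combined degree $O(\rho)$, diameter $O(\log_\rho n+\alpha(\rho))$ and lightness $O(\rho\log_\rho n)$, where $\alpha$ is the inverse-Ackermann function. Bhore and Milenkovi\'c \cite{BM25} obtained lightness $O(hn^{2/h})$ for diameter exactly $h$. Diameter $O(\log n)$ forces lightness $\Omega(\log n)$ \cite{DES08}.

With faults, the best result that controls the diameter is due to Solomon \cite{Sol14}, who improved on \cite{CLNS13}. It gives degree $O(k)$, diameter $O(\log n)$ and lightness $O(k^2+k\log n)$, in time $O(n\log n+kn)$. Le, Solomon and Than \cite{LST23} later reached lightness $O(k^2)$ with the same degree and running time, but without a diameter guarantee. Two gaps remain. The first is the distance between $k^2+k\log n$ and the lower bound $k^2+\log n$. The second is the factor of $\log k$ that separates the result of \cite{Sol14} from the lower bound tradeoff stated there.

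\begin{question}
Must a $k$-FT spanner with diameter $O(\log n)$ pay the lightness $\log n$ once for every fault?
\end{question}
\begin{question}
Can degree $O(k)$, diameter $O(\log_k n)$ and lightness $O(k^2+k\log_k n)$ be achieved together? More generally, what is the optimal tradeoff among the number of faults, the degree, the diameter and the lightness?
\end{question}

\head{Our Results.}
We answer both questions. The logarithmic term has to be paid only once: degree $O(k)$, diameter $O(\log n)$ and lightness $O(k^2+\log n)$ are achievable in time $O(n\log n+kn)$. The combination in Question 2 is achievable as well. Both are special cases of a tradeoff that is tight in the entire range. Table \ref{tab} compares it with earlier work.

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Reference & Faults & Degree & Diameter & Lightness & Running time\\ \hline
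\cite{ES13} & $0$ & $\rho$ & $\log_\rho n+\alpha(\rho)$ & $\rho\log_\rho n$ & $n\log n$\\
\cite{CLNS13} & $k$ & $k^2$ & $\log n$ & $k^2\log n$ & $n\log n+k^2n$\\
\cite{Sol14} & $k$ & $k$ & $\log n$ & $k^2+k\log n$ & $n\log n+kn$\\
\cite{LST23} & $k$ & $k$ & unspecified & $k^2$ & $n\log n+kn$\\ \hline\hline
{\bf New} & $k$ & $k$ & $\log n$ & $k^2+\log n$ & $n\log n+kn$\\
{\bf New} & $k$ & $k+\rho$ & $\log_\rho n$ & $k^2+\rho\log_\rho n$ & $n\log n+kn$\\
{\bf New} & $k$ & $k$ & $\rho\log_\rho n$ & $k^2+\log_\rho n$ & $n\log n+kn$\\ \hline
\end{tabular}
\caption{\label{tab}\footnotesize Spanners for Euclidean and doubling metrics. Factors that depend only on $\eps$ and $d$ are omitted.}
\end{table}

\head{1.2 ~Doubling Metrics.}
A metric has \emph{doubling dimension} at most $d$ if every ball is covered by $2^d$ balls of half its radius. Subsets of $\mathbb R^d$ have doubling dimension $O(d)$. All the results in Table \ref{tab} hold in this wider setting.

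Let $\alpha_h$ be the $h$th function of the inverse-Ackermann hierarchy, as defined in \cite{Sol11}, rounded up to at least $1$. We recall that $\alpha_{h+2}\le\alpha_h$, that $\alpha_h(n)=O(\log^*n)$ for $h\ge4$, and that $\alpha_h(n)=O(1)$ for $h\ge2\alpha(n)+2$.

\begin{theorem}\label{main}
Let $(X,\delta)$ be an $n$-point metric of doubling dimension $d\ge1$. Let $0<\eps<1/2$, $1\le k\le n-2$ and $2\le\rho\le n$. A $k$-FT $(1+\eps)$-spanner with either of the following sets of guarantees can be built in time $\eps^{-O(d)}(n\log n+kn)$.
\begin{enumerate}
\item Diameter $O(d\log_\rho n)$, degree $\eps^{-O(d)}(k+\rho)$, lightness $\eps^{-O(d)}(k^2+\rho\log_\rho n)$, and at most $\eps^{-O(d)}n\,(k+\alpha_{\lceil\log_\rho n\rceil}(n))$ edges.
\item Diameter $O(\rho\log_\rho n)$, degree $\eps^{-O(d)}k$ and lightness $\eps^{-O(d)}(k^2+\log_\rho n)$.
\end{enumerate}
\end{theorem}

The hidden constants are absolute, and the case $k=0$ is covered by $k=1$. Part 2 with $\rho=2$ answers Question 1, and part 1 with $\rho=k$ gives the combination in Question 2.

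The theorem also adds a diameter bound to the guarantees of \cite{LST23}. Fix $\eps$ and $d$. If $k^2\le\log n$, then degree $O(k)$ and lightness $O(k^2)$ come with diameter $O(k^2n^{1/k^2})$; take $\rho=n^{1/k^2}$ in part 2. Otherwise they come with diameter $O(\log n/\log(2+k^2/\log n))$; take $\rho=\max\{2,k/\sqrt{\log n}\}$ in part 1.

\head{1.3 ~Optimality.}
The matching lower bounds are known. Let $H$ be a $k$-FT $(1+\eps)$-spanner with diameter $h$, and let $\vartheta_n$ denote the points $1,\ldots,n$ on the line.
\begin{itemize}
\item Every point has at least $k+1$ neighbors. Hence $H$ has $\Omega(kn)$ edges, and on $\vartheta_n$ it has lightness $\Omega(k^2)$. Counting the points within $h$ hops of one point shows that the degree is also at least $n^{1/h}-1$.
\item By Dinitz et al.\ \cite{DES08}, the lightness on $\vartheta_n$ is $\Omega(hn^{1/h})$ if $h<\log n$. If $h\ge\log n$, it is $\Omega(\Psi)$ for some $\Psi$ with $h=\Omega(\Psi n^{1/\Psi})$. For $h=O(\rho\log_\rho n)$ this gives $\Omega(\log_\rho n)$.
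\item Some $n$-point subsets of the line require $\Omega(n\alpha_h(n))$ edges \cite{LMS23}; see also \cite{CG06}.
\end{itemize}
Applying part 1 with $\rho=n^{1/h}$ when $h<\log n$, and part 2 with $\rho\log_\rho n=\Theta(h)$ otherwise, gives the following.

\begin{corollary}
Fix $\eps$ and $d$. For all $k$ and $h$, a single $k$-FT $(1+\eps)$-spanner with diameter $O(h)$ matches, up to constant factors, the worst-case lower bounds for diameter $h$ on the degree, the number of edges and the lightness.
\end{corollary}

\noindent{\bf Remark.} We do not determine the tradeoff for an exact diameter, as \cite{BM25} do for the lightness when $k=0$. In that setting the additive formula is false. Diameter $2$ costs lightness $O(n)$ without faults \cite{BM25}, but it costs $\Omega(kn)$ on $\vartheta_n$ when $k\le n/8$. To see this, call a point \emph{rich} if it has at least $(k+1)/2$ edges of weight at least $n/4$. If a point of the first quarter and a point of the last quarter are non-adjacent, they have $k+1$ common neighbors, so one of them is rich. Thus either the whole first quarter is rich, or all but at most $(k+1)/2$ points of the last quarter are. In both cases the weight is $\Omega(kn^2)$.

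\head{1.4 ~Our and Previous Techniques.}
The term $k\log n$ in \cite{Sol14} arises because edges on $\log n$ distance scales are replaced by matchings of size $k+1$. This protects each edge against all $k$ faults. The adversary, however, has only $k$ faults to spend on all the scales together.

We therefore build a graph, the \emph{core}, with two kinds of edges. The \emph{strong} edges suffice for the stretch and are very light; each gets $k+1$ copies. The \emph{weak} edges reduce the diameter and account for the logarithmic lightness. For diameter $O(\log n)$, each of them gets only $O(1+k/\log n)$ copies, so the faults can destroy $O(\log n)$ weak edges. Our main lemma (Section 5) shows that this adds only $O(\log n)$ hops in total. The route follows a path of a light spanner and drops to lower scales near the destroyed edges.

To make copies of the core we use a short reduction (Section 3) to well-separated groups of $k+1$ points. It takes the place of the surrogate selection procedures of \cite{Sol14,LST23}.

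Several ingredients come from earlier work. The groups are chosen greedily, like the density nets of \cite{CDG06}, and are joined by matchings as in \cite{Sol14}. Our funnels adapt the single-sink spanners of \cite{ADMSS95,CLN12}. Lifting a light spanner into a net hierarchy is the idea behind the light net-forest of \cite{LST23}. Cross edges are from \cite{GGN04,CGMZ05}, Lemma \ref{pad} is the packing property of the net-trees of \cite{HM06}, and Lemma \ref{tree} is a variant of the tree shortcutting of \cite{SE10}.

\head{1.5 ~Organization.}
Section 2 collects the tools. Section 3 derives Theorem \ref{main} from the properties of the core. Section 4 builds the core and bounds its degree and weight, and Section 5 bounds its diameter. Section 6 gives the implementation.

\section{Preliminaries}

We assume that all distances exceed $1$ and that $\eps\le1/16$. It suffices to prove stretch $1+O(\eps)$, since $\eps$ can be rescaled. Write $W=\omega(MST(X))$, and let $B(p,R)$ be the closed ball of radius $R$ around $p$. A \emph{$t$-packing} is a set whose pairwise distances exceed $t$. We do not distinguish walks from paths, and we ignore loops. The next fact is standard.

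\begin{fact}\label{pack}
(1) For $0<t\le R$, a ball of radius $R$ is covered by $(2R/t)^{O(d)}$ sets of diameter less than $t$. The same bound holds for the size of a $t$-packing in the ball.
(2) Every subset of $X$ has a closed tour of weight at most $2W$. Hence a $t$-packing with at least two points has at most $2W/t$ points.
\end{fact}

We use two results as black boxes; the first builds on \cite{Got15}. A path on the nodes of a tree is \emph{monotone} if it is a subsequence of the tree path between its endpoints.

\begin{theorem}[\cite{FS20,BLW19}]\label{light}
Every $n$-point metric of doubling dimension $d$ has a $(1+\eps)$-spanner with degree and lightness $\eps^{-O(d)}$, which can be built in time $\eps^{-O(d)}n\log n$.
\end{theorem}

\begin{theorem}[\cite{Sol11}]\label{ack}
For an $N$-node tree and $h\ge4$, one can find in time $O(N\alpha_h(N))$ a set of $O(N\alpha_h(N))$ edges that joins any two nodes by a monotone path with at most $h$ edges.
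\end{theorem}

\begin{lemma}[Shortcuts of Small Degree]\label{tree}
For an $N$-node tree $T$ and integers $\tau\ge2$, $h\ge4$, one can find in time $O(N\log N)$ a graph with $O(N\alpha_h(N))$ edges and degree $\deg(T)+O(\tau)$ that joins any two nodes by a monotone path with $O(h+\log_\tau N)$ edges.
\end{lemma}
\begin{proof}
Keep the edges of $T$ and root it. Starting with $T$, we recursively process subtrees $T'$ that have at most two outgoing edges. The endpoints in $T'$ of these edges are the \emph{ports} of $T'$.

Scan $T'$ bottom-up. Whenever the remaining subtree of a node has more than $|T'|/\tau$ nodes, select the node and cut that subtree off. Add the ports and close under least common ancestors. The resulting set $Q$ has $O(\tau)$ nodes. Each component of $T'\setminus Q$ has at most $|T'|/\tau$ nodes and at most two outgoing edges, and these end in $Q$. The ancestor relation makes $Q$ a tree whose paths are monotone in $T$. Apply Theorem \ref{ack} to this tree, join each port of $T'$ to all of $Q$, and recurse on the components. Every node belongs to exactly one set $Q$, which gives the size, degree and time bounds.

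A node $u$ of $T'$ reaches a port $x$ of $T'$ monotonically as follows. If $u\in Q$, one edge suffices. Otherwise, go recursively to the appropriate port of $u$'s component, take a tree edge into $Q$, and take one edge to $x$. This uses $O(1+\log_\tau N)$ edges. Now, given $u$ and $v$, consider the last subtree that contains both. Their tree path meets its set $Q$. They reach the first and last nodes of $Q$ on that path as just described, and these two nodes are joined by at most $h$ edges.
\end{proof}

\head{Hierarchical Nets.}
Let $Y_0=X$, and let $Y_i$ be a maximal $16^i$-packing in $Y_{i-1}$. The parent of a point of $Y_{i-1}$ is a \emph{nearest} point of $Y_i$. The points of $X$ whose ancestor in $Y_i$ is $y$ form a \emph{level-$i$ cluster} with \emph{center} $y$. One set may be a cluster on an interval of levels, and it has the same center on all of them. The distinct clusters form the \emph{cluster tree}. It has fewer than $2n$ nodes, and each internal node has between $2$ and $2^{O(d)}$ children.

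\begin{lemma}[Clusters are Padded]\label{pad}
A level-$i$ cluster $S$ with center $y$ satisfies $B(y,16^i/4)\subseteq S\subseteq B(y,2\cdot16^i)$. Consequently, if a point outside $S$ lies within distance $\gamma16^i$ of $y$, where $\gamma\ge2$, then $i$ is among the last $O(\log\gamma)$ levels of $S$.
\end{lemma}
\begin{proof}
A point is within $\sum_{j\le i}16^j<2\cdot16^i$ of its level-$i$ ancestor. Suppose that $\delta(x,y)\le16^i/4$ and $i\ge1$. Then the level-$(i-1)$ ancestor of $x$ is within $16^i/4+16^i/8<16^i/2$ of $y$, so its parent is $y$. For $i=0$ we have $x=y$. The last assertion follows by applying the first inclusion at higher levels.
\end{proof}

\head{Surrogates and Close Clusters.}
The \emph{surrogate} of a singleton cluster is its point. The surrogate of any other cluster is the leftmost leaf of its second child. Thus each point is the surrogate of at most two clusters. Let $s_i(x)$ be the surrogate of the level-$i$ cluster of $x$, so that $\delta(x,s_i(x))\le4\cdot16^i$.

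Let $\gamma\ge16$ and $i\le j$. A level-$i$ cluster $S$ and a level-$j$ cluster $S'\ne S$ are \emph{$\gamma$-close} if $16^j\le\gamma16^i$ and their centers are within distance $\gamma16^i$. The multigraph $U(\gamma)$ has an edge between the surrogates of $S$ and $S'$ for each such tuple $(S,i,S',j)$.

\begin{lemma}\label{close}
The degree of $U(\gamma)$ is $\gamma^{O(d)}$.
\end{lemma}
\begin{proof}
Consider a tuple $(S,i,S',j)$. A point of $S'\setminus S$ lies within $3\gamma16^i$ of the center of $S$, so $i$ is among the last $O(\log\gamma)$ levels of $S$. If $S$ and $S'$ are disjoint, then similarly $j$ is among the last $O(\log\gamma)$ levels of $S'$. Otherwise $S\subsetneq S'$, so $S'$ is not a level-$i$ cluster, and $j$ is among its first $O(\log\gamma)$ levels. Thus each cluster takes part on $O(\log\gamma)$ levels. On each of them it has $\gamma^{O(d)}$ partners, by Fact \ref{pack}.
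\end{proof}

\section{Fault-Tolerant Spanners from a Core}

In this section we derive Theorem \ref{main} from the following proposition, which is proved in Sections 4 and 5. All running times are deferred to Section 6.

\begin{proposition}[The Core]\label{core}
There is an absolute constant $\lambda\ge1$ for which the following holds. Let $C\subseteq X$ have $N\le n/2$ points, let $16\le a\le b$ be powers of $16$, and let $2\le\tau\le n$ and $h\ge4$ be integers. Put $\theta=(a/\eps)^{\lambda d}$ and $\ell=\lceil\log_bn\rceil$. There is a multigraph on $C$, each of whose edges is labeled \emph{strong} or \emph{weak}, with the following properties.
\begin{enumerate}
\item It has $\eps^{-O(d)}N\alpha_h(n)$ edges and degree $\theta+O(\tau)$. Each vertex has at most $\theta$ weak edges.
\item The strong edges weigh at most $\theta\alpha_h(n)W$ in total, and the weak edges at most $\theta\ell W$.
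\item After any $f$ weak edges are deleted, every two points of $C$ are still joined by a $(1+O(\eps))$-spanner path with $O(\Lambda(f))$ edges, where
\[\Lambda(f)=h+\log_\tau n+\frac ba\,(\ell+fb).\]
\end{enumerate}
\end{proposition}

\subsection{The Construction}

Write $K=k+1$. The construction depends on $a,b,\tau,h$ and on an integer $1\le w\le K$. All of these are fixed in Section 3.4.

\head{3.1.1 ~Radii, Hubs and Groups.}
Let $r^*(p)$ be the least $R$ with $|B(p,R)|\ge K$. Note that $r^*(p)\le r^*(q)+\delta(p,q)$. We work with arbitrary values $r(p)$ such that $r^*(p)\le r(p)\le320\,r^*(p)$.

\begin{lemma}\label{radii}
(1) $\sum_pr(p)=O(KW)$.
(2) A set of diameter less than $r(p)/320$ that contains $p$ has fewer than $K$ points. Hence, for $t\le R$, a ball of radius $R$ has at most $K(2R/t)^{O(d)}$ points $p$ with $r(p)\ge t$.
\end{lemma}
\begin{proof}
On a tour of weight at most $2W$, the radius $r^*(p)$ is at most the weight of the $K-1$ edges that follow $p$. Summing over $p$ gives (1). The first claim of (2) holds by the definition of $r^*$, and the second follows from Fact \ref{pack}.
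\end{proof}

Scan the points by non-decreasing $r(p)$. If an earlier \emph{hub} lies within distance $r(p)/\eps$ of $p$, let $c(p)$ be an earlier hub within distance $2r(p)/\eps$. If no earlier hub lies within $2r(p)/\eps$, make $p$ a hub and put $c(p)=p$. In the remaining case either action is allowed. The set $C$ of hubs satisfies
\begin{equation}\label{hubs}
\delta(c,c')>\frac{\max\{r(c),r(c')\}}{\eps}\ \ (c\ne c'),\qquad \delta(p,c(p))\le\frac{2r(p)}{\eps},\qquad r(c(p))\le r(p).
\end{equation}
The \emph{group} $\Gamma(c)$ of a hub $c$ consists of $K$ points of $B(c,r(c))$, numbered $1,\ldots,K$. By (\ref{hubs}) the groups are disjoint, so $N=|C|\le n/K$.

For each point $p$, fix a family $\mathcal S(p)$ of $\eps^{-O(d)}$ sets that cover $B(p,r(p)/\eps^2)$, lie in $B(p,2r(p)/\eps^2)$, and have diameter at most $\eps^2r(p)/10^6$. From each set take a point $z$ of minimum $r(z)$. If $r(z)\le r(p)$, call $c(z)$ a \emph{target} of $p$. The hub $c(p)$ is a target of $p$ as well. Every target $c$ of $p$ satisfies
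\begin{equation}\label{target}
r(c)\le r(p),\qquad\delta(p,c)\le3r(p)/\eps^2.
\end{equation}

\head{3.1.2 ~The Edges.}
The spanner $H$ has three types of edges.

\smallskip\noindent\emph{Local edges.} Join $p$ and $q$ whenever $\delta(p,q)\le\min\{r(p),r(q)\}/\eps^2$.

\smallskip\noindent\emph{Funnels.} The \emph{clients} of a hub $c$ are the points outside $\Gamma(c)$ that have $c$ as a target. Sort them by non-decreasing radius. By (\ref{target}), a client $p$ and all its predecessors lie in $B(c,3r(p)/\eps^2)$. So Lemma \ref{radii}(2) provides an integer $\mu=\eps^{-O(d)}K$, with $\mu\ge K$, such that
\begin{equation}\label{decay}
r(p')\le\eps^3r(p)\quad\mbox{whenever $p'$ precedes $p$ by at least $\mu$ positions.}
\end{equation}
Cut the list into blocks $A_1,A_2,\ldots$ of $\mu$ clients each, the last possibly smaller, and put $A_0=\Gamma(c)$. The \emph{gates} of $A_0$, and of every block other than the last, are its first $K$ members. For $j\ge1$, join every client in $A_j$ to all gates of $A_{\max\{j-2,0\}}$. Also join the $i$th gate of $A_j$, if it exists, to the $i$th gate of $A_{\lfloor j/\tau\rfloor}$.

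\smallskip\noindent\emph{Copies of the core.} Make each group a clique, and apply Proposition \ref{core} to $C$. For a strong edge $(c,c')$, join the $i$th point of $\Gamma(c)$ to the $i$th point of $\Gamma(c')$ for all $i\le K$. For a weak edge, do so only for $i\le w$.

\subsection{Degree and Weight Analysis}

\begin{lemma}\label{cost}
The graph $H$ has degree $\eps^{-O(d)}(K+\tau)+\theta$, at most $\eps^{-O(d)}n(K+\alpha_h(n))$ edges, and lightness $\eps^{-O(d)}K^2+O(K\theta\alpha_h(n)+w\theta\ell)$.
\end{lemma}
\begin{proof}
If $(p,q)$ is a local edge, then $r(p)\le320(r(q)+\delta(p,q))\le640\,r(q)/\eps^2$. By Lemma \ref{radii}(2), $q$ lies in a set of $\mathcal S(p)$ with fewer than $K$ points. So $p$ has $\eps^{-O(d)}K$ local edges, each of weight at most $r(p)/\eps^2$.

A point is a client in $\eps^{-O(d)}$ funnels and a group member in at most one. Its degree in each of them is $O(\mu+\tau)$. In each funnel a client $p$ creates at most $K+1$ edges. These lead to earlier clients or to the group, so by (\ref{target}) each weighs at most $6r(p)/\eps^2$. Thus there are $\eps^{-O(d)}Kn$ local and funnel edges. By Lemma \ref{radii}(1), their total weight is $\eps^{-O(d)}K^2W$.

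The cliques have degree $K-1$ and weight at most $K^2\sum_{c\in C}r(c)$. This sum is $O(W)$: for $N\ge2$ apply (\ref{hubs}) along a tour of $C$, and for $N=1$ use $r^*\le W$. Finally, a copy of a core edge $(c,c')$ weighs at most $(1+2\eps)\delta(c,c')$, by (\ref{hubs}). The remaining bounds follow from Proposition \ref{core} and $KN\le n$.
\end{proof}

\subsection{Fault-Tolerance and Stretch}

Fix $F\subseteq X$ with $|F|\le k$. A core edge is \emph{destroyed} if all its copies have an endpoint in $F$. The copies of one edge are vertex-disjoint, so no strong edge is destroyed. Each point lies on at most $\theta$ copies of weak edges. Hence the number $f$ of destroyed edges satisfies
\begin{equation}\label{destroyed}
f\le k\theta/w,\qquad\mbox{and $f=0$ if $w=K$.}
\end{equation}

\begin{lemma}[From a Point to Its Target]\label{funnel}
Let $c$ be a target of $p\notin F$. Then $H\setminus F$ has a path from $p$ to $\Gamma(c)$ with $O(\log_\tau n)$ edges and weight at most $\delta(p,c)+2r(c)+O(\eps r(p))$.
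\end{lemma}
\begin{proof}
We may assume that $p$ is a client, say $p\in A_j$. From each gate of $A_{\max\{j-2,0\}}$, follow the edges between gates down to $A_0$. These $K$ paths are vertex-disjoint, so one of them, $g_1,\ldots,g_m$, avoids $F$. Here $m=O(\log_\tau n)$ and $g_m\in\Gamma(c)$. For $t<m$, (\ref{decay}) gives $r(g_t)\le\eps^{3t}r(p)$, and then (\ref{target}) gives $\delta(g_t,c)\le3\eps^{3t-2}r(p)$. The path $p,g_1,\ldots,g_m$ weighs at most $\delta(p,c)+2\sum_{t\le m}\delta(g_t,c)$, which is within the stated bound.
\end{proof}

\begin{lemma}[From Group to Group]\label{groups}
Any $u\in\Gamma(c)\setminus F$ and $u'\in\Gamma(c')\setminus F$ are joined in $H\setminus F$ by a path with $O(\Lambda(f))$ edges and weight at most $(1+O(\eps))\delta(c,c')+2r(c)+2r(c')$.
\end{lemma}
\begin{proof}
Take the path of Proposition \ref{core}(3) that avoids the destroyed edges. Replace each of its edges by a surviving copy, and connect the copies by clique edges. A clique edge at an intermediate hub $c''$ weighs at most $2r(c'')$. By (\ref{hubs}), this is at most $2\eps$ times the weight of the next core edge.
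\end{proof}

\begin{lemma}\label{stretch}
Any $p,q\notin F$ are joined in $H\setminus F$ by a $(1+O(\eps))$-spanner path with $O(\Lambda(f))$ edges.
\end{lemma}
\begin{proof}
Write $D=\delta(p,q)$ and assume $r(p)\ge r(q)$. If $r(q)\ge\eps^2D$, then $(p,q)$ is a local edge. Otherwise $r(p)\le320(r(q)+D)=O(D)$. Also, the target $c'=c(q)$ of $q$ has $r(c')\le\eps^2D$ and $\delta(q,c')\le2\eps D$.

We claim that $p$ has a target $c$ with $r(c)\le\eps^2D$ that lies within distance $O(\eps D)$ of $p$ or of $q$. If $r(p)<\eps^2D$, take $c=c(p)$. Otherwise $q$ belongs to a set of $\mathcal S(p)$. The point $z$ taken from that set has $r(z)\le r(q)\le r(p)$, so $c=c(z)$ is a target of $p$. It satisfies $r(c)\le r(q)$ and $\delta(c,q)\le2r(z)/\eps+\eps^2r(p)=O(\eps D)$, as claimed.

It follows that $\delta(p,c)+\delta(c,c')+\delta(c',q)\le(1+O(\eps))D$. Apply Lemma \ref{funnel} to $(p,c)$ and to $(q,c')$, and connect the two paths by Lemma \ref{groups}.
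\end{proof}

\subsection{Choosing the Parameters}

\noindent\emph{Part 1 of Theorem \ref{main}.}
Put $\tau=\lceil\rho\rceil$ and $h=\lceil\log_\rho n\rceil+4$. Let $a=b$ be the largest power of $16$ with $a^{6\lambda d}\le\rho$, or $16$ if this is larger. Then $b\le\theta$, $\theta^6\le\eps^{-O(d)}\rho$ and $\ell=O(d\log_\rho n)$. Put $w=\min\{K,\lceil k\theta b/\ell\rceil\}$. By (\ref{destroyed}) we have $fb\le\ell$, so the diameter is $O(d\log_\rho n)$.

The degree and size bounds follow from Lemma \ref{cost}. For the lightness,
\[K\theta\alpha_h(n)+w\theta\ell\ \le\ K\theta\alpha_h(n)+\theta\ell+K\theta^3\ \le\ 2K^2+\theta^2\alpha_h(n)^2+\theta\ell+\theta^6.\]
Since $\alpha_h(n)^2=O(\log n)=O(\log\rho\cdot\log_\rho n)$ and $\theta^2\le\eps^{-O(d)}\rho^{1/3}$, each of the last three terms is at most $\eps^{-O(d)}\rho\log_\rho n$.

\medskip\noindent\emph{Part 2 of Theorem \ref{main}.}
Put $\tau=2$, $h=\lceil\log n\rceil+4$ and $a=16$. Then $\alpha_h(n)=O(1)$ and $\theta=\eps^{-O(d)}$. Let $b$ be the largest power of $16$ with $b^2\le\rho$, or $16$ if this is larger. Then $b^2=O(\rho)$ and $\ell=O(\log_\rho n)$. Put $w=\min\{K,\lceil k\theta/\ell\rceil\}$. By (\ref{destroyed}) we have $f\le\ell$, so the diameter is $O(\log n+b^2\ell)=O(\rho\log_\rho n)$. Since $w\theta\ell\le\theta\ell+k\theta^2$, Lemma \ref{cost} gives degree $\eps^{-O(d)}k$ and lightness $\eps^{-O(d)}(k^2+\log_\rho n)$.

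\section{A Light Core}

In this section we build the core and prove parts 1 and 2 of Proposition \ref{core}. We may assume that $N\ge2$. From now on, clusters and surrogates refer to the hierarchy of $(C,\delta)$, a metric of doubling dimension at most $2d$. Let $G$ be the spanner of Theorem \ref{light} for $C$, and write $W_G=\omega(G)$. Then $\omega(MST(C))\le W_G\le\eps^{-O(d)}W$.

Write $a=16^\kappa$, $b=16^\beta$ and $\gamma=2a/\eps$. Using Lemma \ref{close}, fix $\Delta=\gamma^{O(d)}$ that is at least $\gamma$ and at least $2\deg(U(\gamma))+4$. Let $i_0$ be the least level with $16^{i_0}\ge\Delta W_G/N$. Since $W_G\ge N/2$, we have $16^{i_0}\le16\Delta W_G/N$.

Every $\beta$th level from $i_0$ on is a \emph{tier}. For $m\ge0$ put
\[i_m=i_0+m\beta,\qquad\sigma_m=16^{i_m},\qquad R_m=\sigma_m/\eps,\qquad\pi_m(x)=s_{i_m}(x).\]
Thus $R_{m+1}=bR_m$ and $\delta(x,\pi_m(x))\le4\sigma_m$. The core has three types of edges.

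\head{Tier Edges.}
For $0\le m<\ell$, the \emph{tier-$m$ edges} are the following.
\begin{itemize}
\item The edges of $U(\gamma)$ between two level-$i_m$ clusters. They include $(\pi_m(x),\pi_m(y))$ whenever $\delta(x,y)\le aR_m$.
\item The \emph{link} $(\pi_m(z),z)$, for each surrogate $z$ of a level-$i_{m+1}$ cluster.
\end{itemize}
Tier-$0$ edges are strong. The edges of all other tiers are weak, and they are the only weak edges.

\head{Lifts.}
For an edge $e=(u,v)$ of $G$, let $j=j(e)$ be the largest integer with $16^j\le\eps\,\omega(e)$. If $j\ge i_0$, add the edge $(s_j(u),s_j(v))$. For $x\in\{u,v\}$, also add the edges $(s_i(x),s_{i'}(x))$ with $i_0\le i<i'\le\min\{i+\kappa,j\}$. All these edges belong to $U(\gamma)$. An edge of $U(\gamma)$ that is requested by several edges of $G$ is added once.

\head{Low Edges.}
Take the edges of $U(32/\eps)$ that join clusters of the same level. Take also the edges of Lemma \ref{tree} for the cluster tree, with each cluster replaced by its surrogate. Of all these, keep those of weight at most $3R_0$.

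\begin{lemma}[Short Distances]\label{low}
Any $x,y\in C$ with $\delta(x,y)\le R_0$ are joined by a $(1+18\eps)$-spanner path of $O(h+\log_\tau n)$ low edges.
\end{lemma}
\begin{proof}
If $\delta(x,y)<1/\eps$, then $(x,y)$ is a low edge. Otherwise choose $i$ with $16^i\le\eps\delta(x,y)<16^{i+1}$. The level-$i$ clusters of $x$ and $y$ are $(32/\eps)$-close, and $\delta(s_i(x),s_i(y))\le\delta(x,y)+8\cdot16^i$. Climb from $x$ to $s_i(x)$ along a monotone path, and do the same for $y$. An edge that enters a cluster whose first level is $i'$ weighs at most $4\cdot16^{i'}$. These levels are distinct along a climb, so each climb weighs less than $5\cdot16^i$. The whole path weighs at most $(1+18\eps)\delta(x,y)\le3R_0$, so none of its edges was discarded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}, parts 1 and 2]
A tier-$m$ link that is not a loop joins a cluster whose last tier is $m$ to the cluster that contains it in tier $m+1$, whose first tier is $m+1$. So each cluster has at most two links, and each point at most four. Hence tier edges and lifts together have degree at most $\Delta$.

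By Fact \ref{pack}(2), a level $i$ with more than one cluster has at most $2W_G/16^i$ clusters. Summing over $i\ge i_0$ gives at most $3N/\Delta$ clusters. Every tier edge and every lift is incident on the surrogate of one of them, so there are at most $3N$ such edges. By Lemmas \ref{tree} and \ref{close}, there are $\eps^{-O(d)}N\alpha_h(n)$ low edges, and their degree is $\eps^{-O(d)}+O(\tau)$. This proves part 1.

A tier-$m$ edge weighs at most $3aR_m$. So each tier weighs at most $(2W_G/\sigma_m)\cdot\Delta\cdot3aR_m=6a\Delta W_G/\eps$. The edge $(s_i(x),s_{i'}(x))$ weighs at most $4\cdot16^{i'}$, so the lifts of $e$ weigh $O(\kappa\,\omega(e))$, and all lifts weigh $O(\kappa W_G)$. Finally, $R_0\le16\Delta W_G/(\eps N)$, so the low edges weigh $\eps^{-O(d)}\alpha_h(n)\Delta W_G$. Part 2 follows for a large enough $\lambda$.
\end{proof}

\section{Diameter}

In this section we prove part 3 of Proposition \ref{core}. Suppose that $f$ weak edges are deleted, $f_m$ of them from tier $m$. Note that $f_0=0$. All paths below avoid the deleted edges. A point is \emph{$m$-damaged} if it is an endpoint of a deleted tier-$m$ edge. It is \emph{$m$-safe} if no $m$-damaged point lies within distance $R_{m+1}$ of it.

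\head{5.1 ~Two Basic Moves.}
Let $0\le m<\ell$. An edge $e$ of $G$ is \emph{$m$-short} if $\omega(e)\le aR_m$, and \emph{$m$-long} otherwise. Its \emph{$m$-cost} is $\omega(e)/(aR_m)$ if it is short, and $\log_a(\omega(e)/R_m)$ if it is long. In both cases the cost is at most $\omega(e)/(aR_m)$.

\begin{lemma}[Moving Along a Tier]\label{along}
Let $Q$ be a path in $G$ from $x$ to $y$ of total $m$-cost $\xi$. Suppose that $\pi_m(u)$ is not $m$-damaged for any endpoint $u$ of an $m$-short edge of $Q$. Then $\pi_m(x)$ and $\pi_m(y)$ are joined by a path with $O(1+\xi)$ edges and weight $(1+O(\eps))\omega(Q)+O(\sigma_m)$.
\end{lemma}
\begin{proof}
Make each long edge a piece. Cut each maximal run of short edges greedily into pieces of weight at most $aR_m$. Two consecutive pieces of a run cost more than $1$ together, and a long edge costs more than $1$. So there are $O(1+\xi)$ pieces.

Replace a short piece from $u$ to $v$ by the tier-$m$ edge $(\pi_m(u),\pi_m(v))$, which has not been deleted. This adds at most $8\sigma_m$ to its weight. Over all short pieces the addition is $O((1+\xi)\sigma_m)=O(\sigma_m+\eps\,\omega(Q))$.

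For a long edge $e=(u,v)$ we have $j=j(e)\ge i_m$, and we use the lifts of $e$. Climb from $\pi_m(u)$ to $s_j(u)$, $\kappa$ levels at a time, cross to $s_j(v)$, and descend to $\pi_m(v)$. Since $16^{j-i_m}\le\omega(e)/R_m$, this takes $O(\log_a(\omega(e)/R_m))$ edges. Their weight is $\omega(e)+O(16^j)=(1+O(\eps))\omega(e)$.
\end{proof}

\begin{lemma}[Changing Tiers]\label{change}
Suppose that $x$ is $m$-safe, or is an endpoint of an edge of $G$ of weight at least $R_{m+1}$. Then $\pi_m(x)$ and $\pi_{m+1}(x)$ are joined by a path with $O(b/a)$ edges and weight $O(\sigma_{m+1})$.
\end{lemma}
\begin{proof}
In the second case the edge $e$ has $j(e)\ge i_{m+1}$, and its lifts provide a path with $\lceil\beta/\kappa\rceil\le b/a$ edges and weight $O(\sigma_{m+1})$.

In the first case, let $z=\pi_{m+1}(x)$, and let $Q$ be a shortest path in $G$ from $x$ to $z$. It weighs at most $8\sigma_{m+1}$, so its $m$-cost is $O(b/a)$. For every vertex $u$ of $Q$, the point $\pi_m(u)$ lies within $9\sigma_{m+1}\le R_{m+1}$ of $x$, and is therefore not $m$-damaged. Go to $\pi_m(z)$ by Lemma \ref{along}, and then take the link $(\pi_m(z),z)$.
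\end{proof}

\head{5.2 ~Obstacles, Zones and Segments.}
Fix $p,q\in C$. By Lemma \ref{low} we may assume that $\delta(p,q)>R_0$. Let $P$ be a shortest path in $G$ from $p$ to $q$, of weight $D\le(1+\eps)\delta(p,q)$. We identify $P$ with the interval $[0,D]$, so that each vertex has a \emph{position}. Subpaths of $P$ are shortest paths, so the positions of two vertices $x,y$ differ by at most $2\delta(x,y)$.

Let $M$ be the largest $m\ge0$ with $R_m\le D/(\ell+f)$, and put $M=0$ if there is none. Since $R_\ell>W_G\ge D$, we have $M<\ell$. Our path will run in tier $M$, except near its ends and near deleted edges.

For $1\le m\le M$, the \emph{$m$-obstacles} are the following open intervals.
\begin{itemize}
\item The intervals $(-R_m,R_m)$ and $(D-R_m,D+R_m)$.
\item For each $m$-damaged point that lies within distance $R_{m+1}$ of a vertex of $P$, one interval of radius $6R_{m+1}$, centered at the position of one such vertex.
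\end{itemize}
There are no $0$-obstacles. Two vertices within $R_{m+1}$ of the same point have positions within $4R_{m+1}$ of each other. Hence, for $0\le m\le M$,
\begin{equation}\label{safe}
\mbox{if $t$ lies in no $m$-obstacle, then every vertex positioned within $R_{m+1}$ of $t$ is $m$-safe.}
\end{equation}

Let $\mathcal O_m$ be the union of all $j$-obstacles with $j\le m$. We define \emph{zones} from the top down. The only $(M+1)$-zone is the real line. For $m=M,\ldots,1$, an \emph{$m$-zone} is a connected component of $\mathcal O_m$ that contains an $m$-obstacle and lies inside an $(m+1)$-zone. There are no $0$-zones. Since $\mathcal O_m\subseteq\mathcal O_{m+1}$, a component of $\mathcal O_m$ that meets an $(m+1)$-zone lies inside it.

For $0\le m\le M$ and an $(m+1)$-zone $J$ with closure $\bar J$, remove the $m$-zones from $\bar J\cap[0,D]$. The closed intervals that remain, some of which may be single points, are \emph{$m$-segments}.

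\begin{lemma}[Segments Avoid Obstacles]\label{seg}
(1) No $m$-segment meets an $m$-obstacle.
(2) The segments can be listed so that they cover $[0,D]$ from left to right, the first and last are $0$-segments, and consecutive ones share an endpoint and belong to adjacent tiers.
(3) There are $O(\ell+f)$ segments.
\end{lemma}
\begin{proof}
An $m$-obstacle that meets $\bar J$ also meets $J$, because it is open. Its component in $\mathcal O_m$ is then an $m$-zone, and was removed. This proves (1).

For (2), list the $m$-segments of an $(m+1)$-zone from left to right, and insert the list of each of its $m$-zones, recursively, in the place of that zone. An endpoint of an $(m+1)$-zone lies outside $\mathcal O_{m+1}$, and hence in no $m$-zone and no $(m+1)$-zone. If it belongs to $[0,D]$, it is thus the common endpoint of an $m$-segment and an $(m+1)$-segment. The points $0$ and $D$ lie in an $m$-zone for every $m\ge1$, so the list starts and ends with $0$-segments.

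For (3), there are at most $2+2f_m$ $m$-zones when $1\le m\le M$. The number of $m$-segments is at most the number of $m$-zones plus the number of $(m+1)$-zones.
\end{proof}

\head{5.3 ~Completing the Diameter Analysis.}
For $t\in[0,D]$, let $v(t)$ be the vertex whose position is nearest to $t$, with ties broken towards $p$. For a segment $[t,t']$, consider the subpath of $P$ from $v(t)$ to $v(t')$. Each of its edges has its midpoint in $[t,t']$. These subpaths, concatenated in the order of the list, form $P$. The path from $p$ to $q$ is assembled from three kinds of parts.
\begin{itemize}
\item Lemma \ref{low} takes us from $p$ to $\pi_0(p)$, and at the end from $\pi_0(q)$ to $q$. It applies because $4\sigma_0\le R_0$.
\item For an $m$-segment $[t,t']$, Lemma \ref{along} takes us from $\pi_m(v(t))$ to $\pi_m(v(t'))$. It applies because the midpoint of an $m$-short edge of the subpath lies in no $m$-obstacle, so by (\ref{safe}) both endpoints of the edge are $m$-safe.
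\item At a point $t$ where an $m$-segment and an $(m+1)$-segment meet, Lemma \ref{change} joins $\pi_m(v(t))$ and $\pi_{m+1}(v(t))$. Indeed, if $v(t)$ is positioned within $R_{m+1}$ of $t$, then it is $m$-safe by (\ref{safe}). Otherwise it is an endpoint of the edge of $P$ that contains $t$, and this edge weighs more than $R_{m+1}$.
\end{itemize}

\noindent\emph{Weight.}
The path weighs $(1+O(\eps))D$, plus $O(\sigma_M)$ for each segment. If $M\ge1$, then $\sigma_M\le\eps D/(\ell+f)$. If $M=0$, there is a single segment, and $\sigma_0=\eps R_0\le\eps D$. In both cases the total is $(1+O(\eps))\delta(p,q)$.

\medskip\noindent\emph{Number of edges.}
The two ends use $O(h+\log_\tau n)$ edges. By Lemma \ref{seg}(3), the tier changes and the additive constants in Lemma \ref{along} account for $O((\ell+f)b/a)$ edges. It remains to bound the costs of the subpaths.

The subpaths of the $M$-segments have total cost at most $D/(aR_M)$. This is less than $(\ell+f)b/a$, because $R_{M+1}>D/(\ell+f)$.

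Now let $m<M$. An $m$-segment lies in the closure of $\mathcal O_{m+1}$, so each of its points is within $6R_{m+2}$ of the position of a vertex. Applying this to midpoints, each edge of its subpath weighs at most $12R_{m+2}$, and so has $m$-cost $O(\log_a(12b^2))=O(b/a)$. We use this bound for the first and last edges of each subpath, which contribute $O((\ell+f)b/a)$ in total. All other edges lie inside their segments. The total length of the $m$-segments is at most the length of $\mathcal O_{m+1}$. Hence these edges cost at most
\[\sum_{m<M}\ \sum_{j=1}^{m+1}\frac{4R_j+24f_jR_{j+1}}{aR_m}\ =\ O\Big(\frac{\ell b}{a}+\frac{fb^2}{a}\Big).\]
Here we summed the first term over $j$ and the second over $m$; both sums are geometric. Altogether the path has $O(\Lambda(f))$ edges. This proves Proposition \ref{core}. \qed

\section{Running Time}

As in \cite{Sol14}, we assume that a distance, and the integer part of a logarithm, can be computed in constant time.

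\head{The Hierarchy.}
Call two level-$i$ clusters \emph{neighbors} if they are $\gamma_0$-close, where $\gamma_0=32/\eps$. The neighbor lists of level $i$ suffice to compute $Y_{i+1}$ and the nearest parents. Build a $2$-spanner by Theorem \ref{light}, and sort its edges. At level $i$ we maintain the graph on the level-$i$ clusters formed by the spanner edges of weight at most $2\gamma_016^i$, without loops or parallel edges. By Fact \ref{pack}, its degree is $\eps^{-O(d)}$. The neighbors of a cluster are found in time $\eps^{-O(d)}$, by a search that is confined to clusters centered within distance $(2\gamma_0+2)16^i$.

Isolated clusters have no neighbors and pass to the next level untouched. By Lemma \ref{pad}, each cluster is non-isolated on only $O(\log\gamma_0)$ levels. New edges are located by union-find, and levels without edges are skipped. So the cluster tree and all non-empty neighbor lists take time $\eps^{-O(d)}n\log n$. We store each cluster as an interval of the leaves, and add jump pointers that find the level-$i$ cluster of a point in time $O(\log n)$.

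\head{Covering a Ball.}
Given $p$, $R\ge1$ and $0<t\le R$, let $j$ be the least level with $16^j\ge R$. Take the level-$j$ cluster of $p$ and those of its neighbors that are centered within $5\cdot16^j$ of its center. Descend to the largest level $i$ with $4\cdot16^i\le t$, or to level $0$ if there is none. Keep the clusters centered within $R+t/2$ of $p$. They have diameter at most $t$, cover $B(p,R)$, and lie in $B(p,2R)$. There are $(2R/t)^{O(d)}$ of them, and the query takes time $O(\log n)+(2R/(\eps t))^{O(d)}$.

\head{Radii and Hubs.}
Let $V_i(p)$ be the union of the level-$i$ cluster of $p$ and the level-$i$ clusters that are $16$-close to it. Then $B(p,16^i)\subseteq V_i(p)\subseteq B(p,20\cdot16^i)$. Put $r(p)=20\cdot16^i$ for the least $i$ with $|V_i(p)|\ge K$. This gives $r^*(p)\le r(p)\le320\,r^*(p)$. For each cluster it suffices to test its first level and the levels on which it has neighbors. One top-down pass then yields all the radii, and the group of a hub $c$ is read off from $V_i(c)$.

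During the scan of Section 3.1.1, each cluster stores a hub that it contains, if there is one. A new hub is recorded by climbing until a cluster that already stores a hub is reached. To process $p$, we cover $B(p,r(p)/\eps)$ with $t=R$ and look for a stored hub.

\head{Local Edges and Funnels.}
One covering query gives $\mathcal S(p)$. Each cluster stores its point of minimum radius, which gives the targets. By the proof of Lemma \ref{cost}, the local edges of $p$ are found by scanning the sets of $\mathcal S(p)$ that have fewer than $K$ points. A single sort of $X$ by radius orders all the client lists.

\head{The Core.}
The spanner $G$, the hierarchy of $C$ and the low edges take time $\eps^{-O(d)}n\log n$. Only $O(\log N)$ levels $i\ge i_0$ have more than one cluster, so we can tabulate the cluster of every point on each of them. These levels have $O(N/\Delta)$ clusters in total. The parents of two $\gamma$-close clusters of the same level are equal or $\gamma$-close, so the tier edges are found top-down in time $2^{O(d)}\Delta$ per cluster. For the lifts, each cluster records the largest $j(e)$ over the edges $e$ of $G$ with an endpoint in it. They are then listed in time $O(\Delta)$ per cluster and $O(1)$ per edge of $G$.

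Finally, the funnels, cliques and matchings are written down in time proportional to their size. By Lemma \ref{cost}, this is at most $\eps^{-O(d)}(kn+n\log n)$. This completes the proof of Theorem \ref{main}.

\end{document}
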